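\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sM}{\mathsf{M}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\II}{II}

\title{Displacement convexity of generalized relative entropies\\ and dimension-free ratios of eigenvalues}
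\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that displacement convexity constrains the whole spectrum of the Hessian
of an entropy at its ground state, independently of the dimension.
For the $\varphi$-relative entropies of Ohta and Takatsu, away from the borderline exponent,
the eigenvalues satisfy $\lambda_k\le C(k/l)^2\lambda_l$ for all $k\ge l\ge1$.
For the ordinary relative entropy this is an estimate for the Laplacian under nonnegative
Bakry--\'Emery curvature, with an absolute constant and the optimal exponent.
In particular, $\lambda_{k+1}\le C\lambda_k$, which answers a question of Funano and Shioya.
We prove the corresponding bound $h_k\le C(k/l)h_l$ for the multi-way isoperimetric constants.
Under a negative lower curvature bound, both results persist above the scale of that bound.
\end{abstract}

\tableofcontents

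\section{Introduction}

The convexity of an entropy along Wasserstein geodesics, discovered by McCann~\cite{Mc},
is a basic source of inequalities whose constants do not involve the dimension.
Ohta and Takatsu \cite{OT1}, \cite{OT2} developed this principle for the
\emph{$\varphi$-relative entropies} $H_\varphi$ on a weighted Riemannian manifold $(M,\omega)$.
The ground state of $H_\varphi$ is $\nu=\sigma\omega$ with $\sigma=\exp_\varphi(-\Psi)$,
and its gradient flow is the \emph{$\varphi$-heat equation}
\[ \frac{\del\rho}{\del t}=\dv_\omega\Big(\frac{\rho\nabla\rho}{\varphi(\rho)}+\rho\nabla\Psi\Big), \]
which includes the Fokker--Planck, porous medium and fast diffusion equations.
They proved that $\Ric_N\ge0$ and $\Hess\Psi\ge K$ imply the $K$-convexity of $H_\varphi$
(\cite[Theorem~5.7]{OT2}).
For $K>0$ they deduced functional inequalities and the concentration of $\nu$.

One of these inequalities has a spectral meaning.
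The linearization of the $\varphi$-heat equation at $\nu$ is generated by
\begin{equation}\label{eq:L}
\cL v:=\frac{1}{\varphi(\sigma)}\dv_\omega(\sigma\nabla v).
\end{equation}
The eigenvalues $0=\lambda_0\le\lambda_1\le\lambda_2\le\cdots$ of $-\cL$ are the rates
at which small perturbations of $\nu$ decay.
Apart from $\lambda_0$, they are also the eigenvalues of the Hessian of $H_\varphi$ at $\nu$
in the sense of Otto~\cite{Ot}.
The $\varphi$-Poincar\'e inequality \cite[Theorem~6.3(iii)]{OT2} says that $\lambda_1\ge K$.
For quadratic $\Psi$ on $\R^n$ and power functions $\varphi$ the entire spectrum is known
(\cite{DM}, \cite{Se}).
It is natural to ask what convexity alone says about the higher eigenvalues.
For $K=0$ there is no preferred scale, so the question concerns their ratios:
can a displacement convex gradient flow have widely separated time scales?
\medskip

This problem has been studied for $\varphi(s)=s$, where $\cL$ is the weighted Laplacian
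of a manifold with nonnegative Bakry--\'Emery curvature.
Since no bound on the dimension is assumed, volume doubling and covering arguments are not available.
Nonetheless, by the work of Ledoux~\cite{Le} and E.~Milman~\cite{Mi},
the spectral gap, the Cheeger constant and the concentration of $\nu$ determine each other up to absolute constants.
Building on this, Funano and Shioya~\cite{FS} proved $\lambda_k\le C_k\lambda_1$ with $C_k$ depending only on $k$.
Funano~\cite{Fu} obtained constants exponential in $k$, both for $\lambda_k$ and for the
multi-way isoperimetric constants $h_k$.
Using the improved Cheeger inequality of Kwok et al.~\cite{KLLOT}, Liu~\cite{Liu} then proved
\begin{equation}\label{eq:Liu}
\lambda_k\le Ck^2\lambda_1,\qquad h_k\le Ck\sqrt{\log(1+k)}\,h_1 .
\end{equation}
All these estimates compare a higher quantity with the first one,
so they leave room for a large gap further up in the spectrum.
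Funano and Shioya asked whether $\lambda_{k+1}\le C\lambda_k$ holds with an absolute constant
(\cite{FS}; see also \cite{Fu}, \cite{Liu}).
To our knowledge, this has remained open.
\medskip

In this article we answer this question in a stronger form.
Our first main theorem (Theorem~\ref{th:main}) gives
\begin{equation}\label{eq:main}
\lambda_k\le C\Big(\frac kl\Big)^2\lambda_l\qquad\text{for all}\ k\ge l\ge1 .
\end{equation}
The exponent $2$ is optimal.
Under $\Ric_\infty\ge0$ and $\Hess\Psi\ge0$, one absolute constant works for all $\varphi$ with
$s\varphi'(s)\le\varphi(s)$.
This covers the weighted Laplacian and the porous medium equations with exponents in $(1,2]$.
The theorem also covers fast diffusion and negative $N$.
In those cases $C$ depends only on the relative distance from the borderline exponent,
and the borderline case itself is not treated.
Our second main theorem (Theorem~\ref{th:iso}) is the isoperimetric counterpart for $\varphi(s)=s$,
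\[ h_k\le C\,\frac kl\,h_l\qquad\text{for all}\ k\ge l\ge1 . \]
Already for $l=1$ this removes the logarithm in \eqref{eq:Liu}.
For $K<0$, both theorems hold for the part of the spectrum lying above the scale given by $|K|$.

The proof of \eqref{eq:main} does not pass through the Cheeger constant.
We map $M$ into a Euclidean space by $l$ eigenfunctions of comparable eigenvalues,
as in the work of Lee, Oveis Gharan and Trevisan~\cite{LOT}.
The second variation formula for $H_\varphi$ shows that the energy of this map
is not concentrated in thin layers. This is the only use of curvature.
An argument modeled on Tanaka's formula shows that most of the energy lies at points
whose images have small neighborhoods of small mass.
Multiplying the eigenfunctions by random plane waves of frequency $r$ then produces
about $rl$ independent test functions.
The proof for $h_k$ combines Ledoux's heat semigroup estimates~\cite{Le}
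with a thresholding step like that of Merriman, Bence and Osher~\cite{MBO}.

Section~\ref{sc:pre} fixes the notation.
In Section~\ref{sc:ad} we describe the spaces under consideration and estimate the Hessian of $H_\varphi$.
Eigenvalues are treated in Section~\ref{sc:eig} and isoperimetric constants in Section~\ref{sc:iso}.
Section~\ref{sc:rem} contains an extension to metric measure spaces and comments on sharpness.
The letters $c,C,C_1,C_2,\dots$ denote positive absolute constants, and $K_-:=\max\{-K,0\}$.

\section{Preliminaries}\label{sc:pre}

\subsection{Weighted Riemannian manifolds}

Let $(M,g)$ be a connected Riemannian manifold of dimension $n\ge2$, possibly with boundary.
Fix $\omega=e^{-f}\vol_g$ with $f\in C^\infty(M)$, and put
$\dv_\omega X:=\dv X-\langle\nabla f,X\rangle$ and $\Delta^\omega v:=\dv_\omega\nabla v$.
For $N\in(-\infty,-1]\cup[n,\infty]$, the \emph{$N$-Ricci curvature} is
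\[ \Ric_N:=\Ric_g+\Hess f-\frac{Df\otimes Df}{N-n}. \]
We use the convention $1/\infty=0$.
The value $N=n$ is allowed only for constant $f$, and then $\Ric_n:=\Ric_g$.
Bochner's formula reads
\[ \Gamma_2(v):=\frac12\Delta^\omega|\nabla v|^2-\langle\nabla v,\nabla\Delta^\omega v\rangle
 =|\Hess v|^2+\Ric_\infty(\nabla v,\nabla v). \]
Here $|\cdot|$ is the Hilbert--Schmidt norm; the operator norm will be denoted by $\|\cdot\|$.
A boundary is \emph{convex} if its second fundamental form $\II$ with respect to the outward normal is nonnegative.
The empty boundary counts as convex.

\begin{lemma}\label{lm:Boch}
For $v\in C^\infty(M)$, put $q:=\Delta^\omega v$ and
$R_N(v):=\Gamma_2(v)-\Ric_N(\nabla v,\nabla v)-q^2/N$.
Then $R_N(v)\ge0$ and
\[ \|\Hess v\|^2\le4\Big(R_N(v)+\frac{q^2}{N^2}\Big). \]
\end{lemma}

\begin{proof}
Let $\tau$ be the trace of $\Hess v$ and let $Y$ be its traceless part.
Since $Df(\nabla v)=\tau-q$, for $N\ne n,\infty$ we have
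\[ R_N(v)=|Y|^2+\frac{\tau^2}{n}+\frac{(q-\tau)^2}{N-n}-\frac{q^2}{N}
 =|Y|^2+\frac{nN}{N-n}\Big(\frac\tau n-\frac qN\Big)^2, \]
and $nN/(N-n)\ge1/2$.
For $N=\infty$ the last expression is valid with the coefficient $n$.
For $N=n$ we have $R_N(v)=|Y|^2$ and $\tau/n=q/N$.
In every case $R_N(v)\ge|Y|^2+(\tau/n-q/N)^2/2$.
Now apply the Cauchy--Schwarz inequality to $\|\Hess v\|\le|Y|+|\tau/n-q/N|+|q/N|$.
\end{proof}

\subsection{$\varphi$-relative entropies}

Let $\varphi:(0,\infty)\longrightarrow(0,\infty)$ be smooth and non-decreasing.
Following \cite{OT2}, we put
\[ \ln_\varphi(s):=\int_1^s\frac{dr}{\varphi(r)},\qquad
 \theta_\varphi:=\sup_{s>0}\frac{s\varphi'(s)}{\varphi(s)}, \]
and write $\exp_\varphi$ for the inverse of $\ln_\varphi$.
We will always have $\theta_\varphi\le3/2$.
Up to an additive constant, the \emph{$\varphi$-relative entropy} with potential $\Psi$ is
\[ H_\varphi(\rho\omega)=\int_M\{u_\varphi(\rho)+\Psi\rho\}\,d\omega,\qquad
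 u_\varphi(s):=\int_0^s\ln_\varphi(r)\,dr. \]
Its \emph{pressure} is
\[ P(s):=su_\varphi'(s)-u_\varphi(s)=\int_0^s\frac{r}{\varphi(r)}\,dr. \]
Since $(r/s)^{\theta_\varphi}\varphi(s)\le\varphi(r)\le\varphi(s)$ for $r\le s$, we have
\begin{equation}\label{eq:P}
\frac{s^2}{2\varphi(s)}\le P(s)\le\frac{s^2}{(2-\theta_\varphi)\varphi(s)}.
\end{equation}
The choice $\varphi(s)=s^{2-m}$ corresponds to the porous medium equation for $m>1$,
to the heat equation for $m=1$, and to the fast diffusion equation for $m<1$.

\section{Admissible spaces and the Hessian of $H_\varphi$}\label{sc:ad}

\begin{definition}[Admissibility]\label{df:adm}
Given $K\in\R$ and $\ve\in(0,1]$, we call $(M,\omega,\varphi,\Psi)$ \emph{$(K,\ve)$-admissible}
if the following hold.
\begin{enumerate}[({A-}1)]
\item Either $M$ is compact with convex boundary, or $M$ has no boundary and is the union of compact domains
$M_i\subset\operatorname{int}M_{i+1}$ with smooth convex boundaries.
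\item $\Psi$ is smooth, $-\Psi$ takes values in the range of $\ln_\varphi$, and the measure
$\mu:=\varphi(\sigma)\omega$ is finite, where $\sigma:=\exp_\varphi(-\Psi)$.
\item For some $N\in(-\infty,-1]\cup[n,\infty]$,
\[ \theta_\varphi\le1+\frac1N-\frac{\ve}{|N|},\qquad
 \frac{P(\sigma)}{\sigma}\Ric_N+\Hess\Psi\ge K. \]
\end{enumerate}
\end{definition}

The assumptions for the $K$-convexity of $H_\varphi$ in \cite[Theorem~5.7]{OT2} are
$\theta_\varphi\le1+1/N$, $\Ric_N\ge0$ and $\Hess\Psi\ge K$.
Thus (A-3) is weaker as regards curvature, but asks for a margin $\ve$ in the exponent.
For $N=\infty$ no margin is required, and we take $\ve=1$.
In the setting of \cite{OT2} with $K>0$ and smooth $\Psi$, the set $\{\sigma>0\}$ satisfies (A-1),
because it is exhausted by sublevel sets of $\Psi$.

\begin{example}\label{ex:adm}
(a) Let $M$ satisfy (A-1), and assume $\omega[M]<\infty$ and $\Ric_\infty\ge K$.
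With $\varphi(s)=s$ and $\Psi\equiv0$ we get a $(K,1)$-admissible space, and $\cL=\Delta^\omega$.
This includes all closed weighted manifolds.
It also includes all open convex subsets of $\R^n$ with a smooth integrable log-concave density, with $K=0$.

(b) Let $M\subset\R^n$ be open and convex, and let $W>0$ be smooth.
Taking for $\varphi$ a power function and for $\Psi$ an affine function of $W$, we obtain the eigenvalue problems
\begin{align*}
-\dv(W^\gamma\nabla v)&=\lambda W^{\gamma-1}v &&(W\ \text{concave},\ \gamma\ge1),\\
-\dv(W^{-\gamma}\nabla v)&=\lambda W^{-\gamma-1}v &&(W\ \text{convex},\ \gamma>n).
\end{align*}
If the weight on the right is integrable, the first is $(0,1)$-admissible
and the second is $(0,1-n/\gamma)$-admissible.
\end{example}

Fix a $(K,\ve)$-admissible space, and set
\[ a:=\frac{\sigma}{\varphi(\sigma)},\qquad
 \Gamma(v,w):=a\langle\nabla v,\nabla w\rangle,\qquad
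 \cE(v,w):=\int_M\Gamma(v,w)\,d\mu. \]
We abbreviate $\Gamma(v):=\Gamma(v,v)$ and $\cE(v):=\cE(v,v)=\int_M|\nabla v|^2\,d\nu$.
The form $\cE$ is closed on $H^1:=\{v\in H^1_{\rm loc}\cap L^2(\mu)\,|\,\cE(v)<\infty\}$.
Its generator is the operator \eqref{eq:L}, with the Neumann condition if $\del M\neq\emptyset$.
As $\nabla\sigma=-\varphi(\sigma)\nabla\Psi$, we have
\begin{equation}\label{eq:L2}
\cL v=a\Delta^\omega v-\langle\nabla\Psi,\nabla v\rangle .
\end{equation}
For $k\ge0$, define
\[ \lambda_k:=\inf_{E\subset H^1,\ \dim E=k+1}\ \sup_{v\in E\setminus\{0\}}\frac{\cE(v)}{\int_Mv^2\,d\mu}. \]
The spectrum need not be discrete.
However, if $\lambda_l<\lambda_k$, then $\lambda_0,\dots,\lambda_l$ lie below the essential spectrum
and are eigenvalues with smooth orthonormal eigenfunctions.
Let $\cN(\lambda)$ be the rank of the spectral projection of $-\cL$ onto $[0,\lambda]$.
Then $\cN(\lambda)\ge k+1$ implies $\lambda_k\le\lambda$.

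We shall not differentiate $a$, since we have no control of its derivative
in terms of the pressure. Instead we use
\[ b:=\frac{P(\sigma)}{\sigma},\qquad \beta:=\frac ab-1. \]
By \eqref{eq:P}, (A-3) and a direct calculation,
\begin{equation}\label{eq:b}
|\beta|\le1,\qquad \beta+\frac1N\ge\frac{\ve}{|N|},\qquad
 \frac a2\le b\le2a,\qquad a\nabla\log b=-\beta\nabla\Psi .
\end{equation}

\begin{proposition}[Hessian estimate]\label{pr:Hess}
Assume that $M$ is compact. If $v\in C^\infty(M)$ satisfies the Neumann condition, then
\[ \int_Ma^2\big\{\|\Hess v\|^2+\beta^2(\Delta^\omega v)^2\big\}\,d\mu
 \le\frac{12}{\ve}\Big(\int_M(\cL v)^2\,d\mu+K_-\,\cE(v)\Big). \]
\end{proposition}

\begin{proof}
Put $X:=\nabla v$, $q:=\Delta^\omega v$, $Z:=\langle\nabla\Psi,X\rangle$, and write $P$ for $P(\sigma)$.
We have $\nabla P=-\sigma\nabla\Psi$ and $\Gamma_2(v)=\dv_\omega(\nabla_XX)-Xq$.
Along $\del M$, the field $X$ is tangential and the normal component of $\nabla_XX$ is $-\II(X,X)$.
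Integrating by parts, we obtain
\begin{align*}
&\int_MP\,\Gamma_2(v)\,d\omega+\int_{\del M}P\II(X,X)\,d\omega_{\del M}\\
&\qquad=\int_M\big\{\sigma XZ-\sigma\Hess\Psi(X,X)+Pq^2-\sigma qZ\big\}\,d\omega,
\end{align*}
where $\omega_{\del M}$ is the induced measure.
By \eqref{eq:L2}, $\int_M\sigma XZ\,d\omega=-\int_MZ(aq-Z)\,d\mu$.
Since $\sigma\omega=a\mu$ and $\sigma a=(1+\beta)P$, it follows that
\begin{equation}\label{eq:2nd}
\begin{split}
\int_M(\cL v)^2\,d\mu
&=\int_M\big\{P\,\Gamma_2(v)+\beta Pq^2+\sigma\Hess\Psi(X,X)\big\}\,d\omega\\
&\quad+\int_{\del M}P\II(X,X)\,d\omega_{\del M}.
\end{split}
\end{equation}
By (A-3) and the convexity of $\del M$, the right hand side is at least
\[ \int_MP\Big\{R_N(v)+\Big(\beta+\frac1N\Big)q^2\Big\}\,d\omega+K\cE(v). \]
From \eqref{eq:b} we get
\[ \frac1{N^2}\le\frac1{|N|}\le\frac1\ve\Big(\beta+\frac1N\Big),\qquad
 \beta^2\le|\beta|\le\frac2\ve\Big(\beta+\frac1N\Big). \]
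Hence Lemma~\ref{lm:Boch} gives
\[ \|\Hess v\|^2+\beta^2q^2\le\frac6\ve\Big\{R_N(v)+\Big(\beta+\frac1N\Big)q^2\Big\}. \]
It remains to note that $P\omega\ge a^2\mu/2$ by \eqref{eq:P}.
\end{proof}

The identity \eqref{eq:2nd} is a Reilly-type formula (cf.\ \cite{KM}).
The first integral on its right hand side is the second variation of $H_\varphi$ at $\nu$
in the direction $\nabla v$ (\cite{Ot}, \cite[Chapter~15]{Vi}).
The squared Wasserstein norm of this direction is $\cE(v)$.
This is why $\lambda_1,\lambda_2,\dots$ are the eigenvalues of the Hessian of $H_\varphi$.

\section{Ratios of eigenvalues}\label{sc:eig}

In the first three subsections we fix $\lambda>0$ with $\lambda\ge K_-$,
and $l\ge1$ orthonormal eigenfunctions $F_1,\dots,F_l$ of $-\cL$
with eigenvalues $\kappa_1,\dots,\kappa_l\in(\lambda/4,\lambda]$.
We add the constant $F_0:=\mu[M]^{-1/2}$, with $\kappa_0:=0$, and consider the map
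\[ F:=(F_0,F_1,\dots,F_l):M\longrightarrow\R^{l+1}. \]
Note that $|F|\ge F_0>0$.
The quantities $|\nabla F|^2$, $\Gamma(F)$ and $\cE(F)$ are sums over the components,
and $\cL$ and $\Delta^\omega$ act componentwise. We have
\begin{equation}\label{eq:iso}
\frac{\lambda l}{4}\le\cE(F)\le\lambda l,\qquad
 \int_M\langle e,F\rangle^2\,d\mu=1\quad\text{for every unit vector}\ e\in\R^{l+1}.
\end{equation}

\subsection{Absence of thin layers}

We first show that a set carrying most of the energy of $F$ carries a definite part of its $L^2$-norm.

\begin{lemma}\label{lm:tail}
Put $B:=2\cdot10^5e^{20}/\ve$. For every Borel set $S\subset M$,
\[ \int_S\Gamma(F)\,d\mu\le\frac14\cE(F)+B\lambda\int_S|F|^2\,d\mu. \]
\end{lemma}

\begin{proof}
We claim that, for every $A>0$,
\begin{equation}\label{eq:tail}
\int_M\big[\Gamma(F)-2e^{20}A|F|^2\big]_+\,d\mu
 \le\frac18\cE(F)+10\sqrt{\frac{\cE(F)Q(F)}{\ve A}},
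\end{equation}
where $Q(F):=\int_M|\cL F|^2\,d\mu+K_-\,\cE(F)$.
Since $Q(F)\le2\lambda\cE(F)$, the lemma follows by choosing $A=10^5\lambda/\ve$.

Suppose first that $M$ is compact.
In this case we prove \eqref{eq:tail} for every smooth map $F$
satisfying the Neumann condition and $|F|>0$.
Take a smooth function $\eta:[0,\infty)\longrightarrow[0,1]$ with
$\eta=0$ on $[0,A]$, $\eta=1$ on $[e^{20}A,\infty)$ and $0\le s\eta'(s)\le1/16$. Set
\[ G:=\frac{b|\nabla F|^2}{|F|^2},\qquad \chi:=\eta(G),\qquad D:=\{G\ge A\}. \]
As $b\ge a/2$, the left hand side of \eqref{eq:tail} is at most
\begin{equation}\label{eq:ibp}
\int_M\chi\Gamma(F)\,d\mu
 =-\int_M\chi\langle F,\cL F\rangle\,d\mu-\int_Ma|F|\big\langle\nabla|F|,\nabla\chi\big\rangle\,d\mu.
\end{equation}
Outside $D$ both $\chi$ and $\nabla\chi$ vanish. On $D$,
\[ \nabla\chi=G\eta'(G)\big\{\nabla\log b+\nabla\log|\nabla F|^2-2\nabla\log|F|\big\}. \]
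We estimate the contributions of these three terms.
By \eqref{eq:b} and \eqref{eq:L2},
\[ a|F|\big\langle\nabla|F|,\nabla\log b\big\rangle
 =-\beta\sum_jF_j\langle\nabla\Psi,\nabla F_j\rangle
 =-\beta\langle F,a\Delta^\omega F-\cL F\rangle . \]
Put $\mathsf{H}:=(\sum_j\|\Hess F_j\|^2)^{1/2}$.
Then $\big|\nabla|\nabla F|^2\big|\le2\mathsf{H}|\nabla F|$ and $\big|\nabla|F|\big|\le|\nabla F|$, so that
\[ a|F|\,\big|\big\langle\nabla|F|,\nabla\log|\nabla F|^2\big\rangle\big|\le2a|F|\mathsf{H},\qquad
 2a|F|\big\langle\nabla|F|,\nabla\log|F|\big\rangle\le2\Gamma(F). \]
Since $0\le G\eta'(G)\le1/16$ and $|\beta|\le1$, the right hand side of \eqref{eq:ibp} is at most
\[ \frac18\cE(F)+\int_D|F|\big\{2|\cL F|+a\mathsf{H}+|\beta|a|\Delta^\omega F|\big\}\,d\mu. \]
On $D$ we have $|F|^2\le2\Gamma(F)/A$.
By Proposition~\ref{pr:Hess}, the $L^2(\mu)$-norm of the expression in braces is at most
$(2+\sqrt{24})\sqrt{Q(F)/\ve}$.
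The Cauchy--Schwarz inequality now gives \eqref{eq:tail}.

If $M$ is not compact, take the domains $M_i$ in (A-1), which are themselves $(K,\ve)$-admissible.
For $v=F_j$, let $v_i\in C^\infty(M_i)$ be the solution to $(1-\cL)v_i=(1-\cL)v$ on $M_i$
with the Neumann condition.
Extend $v_i$ and $\nabla v_i$ by zero.
They are bounded in $L^2(\mu)$ and $L^2(\nu)$, respectively.
Any weak limit is of the form $(w,\nabla w)$, where $w\in H^1$ solves the same equation as $v$
against all test functions in $H^1$. Hence $w=v$. Moreover,
\[ \int_{M_i}\{v_i^2+\Gamma(v_i)\}\,d\mu=\int_{M_i}v_i(1-\cL)v\,d\mu
 \ \longrightarrow\ \int_M\{v^2+\Gamma(v)\}\,d\mu, \]
so the convergence is strong.
The equation shows that $\cL v_i$, extended by zero, converges to $\cL v$ in $L^2(\mu)$ as well.
For $j=0$ we have $v_i=F_0$, so the approximating maps do not vanish.
We can therefore apply \eqref{eq:tail} on $M_i$ and pass to the limit.
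\end{proof}

\subsection{Anti-concentration of the energy}

For $p\in\R^{l+1}\setminus\{0\}$, put $\hat p:=p/|p|$ and $\iota(p):=(\hat p,\log|p|)\in\R^{l+2}$.
Given $r\ge1$, define
\[ \sM_r(p):=\int_M\langle\hat p,F\rangle^2\exp\big(\!-r^2|\iota(p)-\iota(F)|^2\big)\,d\mu. \]
Roughly speaking, $\sM_r(p)$ is the mass of $|F|^2\mu$ that $F$ sends to within distance $|p|/r$ of $p$.
We have $\sM_r\le1$ by \eqref{eq:iso}.
On average with respect to the energy, a factor $1/r$ is gained.

\begin{lemma}\label{lm:anti}
For every $r\ge1$,
\[ \int_M\sM_r(F)\Gamma(F)\,d\mu\le C_1\frac{\lambda l}{r}. \]
\end{lemma}

\begin{proof}
Fix a smooth function $\zeta:[0,\infty)\longrightarrow[0,1]$ equal to $1$ on $[0,1/4]$
and to $0$ on $[1/2,\infty)$, and put
\[ \psi(z):=\zeta(|z|)\sqrt{|z|^2+r^{-2}},\qquad z\in\R^{l+1}. \]
The eigenvalues of the Hessian of a radial function $w(|z|)$ are $w''(|z|)$ and $w'(|z|)/|z|$.
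Hence, with constants independent of $l$ and $r$, we have $|\nabla\psi|\le C$, $\|\Hess\psi\|\le Cr$ and
\begin{equation}\label{eq:psi}
\Hess\psi(z)\ge\frac{r}{(1+r^2|z|^2)^{3/2}}\mathbf{1}_{\{|z|\le1/4\}}-C\,\mathbf{1}_{\{|z|\le1/2\}}.
\end{equation}
Define a smooth function on $\R^{l+1}$ by
\[ V(p):=\int_M|F|^4\psi(z_p)\,d\mu,\qquad z_p:=\frac{p-F}{|F|}. \]
Where $|z_p|\le1/2$, we have $|F|\le2|p|$ and $\langle\hat p,F\rangle^2\ge3|F|^2/4$.
Thus \eqref{eq:iso} yields
\[ \int_{\{|z_p|\le1/2\}}|F|^2\,d\mu\le\frac43. \]
Differentiating under the integral sign, we find $|\nabla V(p)|\le C|p|$, $\|\Hess V\|\le Cr$ and
\begin{equation}\label{eq:V}
\Hess V(p)\ge\int_{\{|z_p|\le1/4\}}\frac{r|F|^2}{(1+r^2|z_p|^2)^{3/2}}\,d\mu-C.
\end{equation}

We compare this integral with $\sM_r(p)$.
Put $s:=\log|p|-\log|F|$, so that $z_p=e^s\hat p-\hat F$.
If $|\iota(p)-\iota(F)|\le1$, then
\[ |z_p|\le(e-1)|s|+|\hat p-\hat F|\le2|\iota(p)-\iota(F)|. \]
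Therefore $|\iota(p)-\iota(F)|\ge\min\{|z_p|/2,1\}$ in all cases.
Consequently, the exponential factor in $\sM_r(p)$ is at most $C(1+r^2|z_p|^2)^{-3/2}$ where $|z_p|\le1/4$,
and at most $e^{-r^2/64}\le C/r$ elsewhere.
Together with \eqref{eq:iso} and \eqref{eq:V}, this shows
\[ \Hess V(p)\ge cr\sM_r(p)-C\qquad\text{for}\ p\neq0. \]

As $\nabla V$ is Lipschitz, $\del_jV(F)\in H^1$ is a test function for the equation of $F_j$.
The matrix $(\Gamma(F_i,F_j))$ is nonnegative definite with trace $\Gamma(F)$. Hence
\begin{align*}
\int_M\{cr\sM_r(F)-C\}\Gamma(F)\,d\mu
&\le\sum_{i,j}\int_M\del_i\del_jV(F)\,\Gamma(F_i,F_j)\,d\mu\\
&=\sum_j\kappa_j\int_MF_j\,\del_jV(F)\,d\mu\le C\lambda(l+1).
\end{align*}
Since $\cE(F)\le\lambda l$, the assertion follows.
\end{proof}

\subsection{Construction of test functions}

\begin{proposition}\label{pr:count}
For every $r\ge1$,
\[ \cN(64Br^2\lambda)\ge\frac{rl}{C_2B}. \]
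\end{proposition}

\begin{proof}
Put $\Lambda:=16C_1$ and $S:=\{\sM_r(F)\le\Lambda/r\}$.
By Lemma~\ref{lm:anti} and \eqref{eq:iso},
\[ \int_{M\setminus S}\Gamma(F)\,d\mu\le\frac{\lambda l}{16}\le\frac14\cE(F). \]
Hence Lemma~\ref{lm:tail} gives
\begin{equation}\label{eq:S}
\int_S|F|^2\,d\mu\ge\frac{\cE(F)}{2B\lambda}\ge\frac{l}{8B}.
\end{equation}

Let $\mathcal{H}$ be the space of $\mathbb{C}^{l+1}$-valued functions on $\R^{l+2}$
that are square integrable for the standard Gaussian measure, regarded as a real Hilbert space.
Using Schoenberg's representation of the Gaussian kernel \cite{Sch}, we define a $C^1$-map
$\Theta:\R^{l+1}\setminus\{0\}\longrightarrow\mathcal{H}$ by
\[ \Theta(p)(\xi):=\exp\big(\sqrt{-1}\,r\langle\xi,\iota(p)\rangle\big)\,p. \]
Since $|D\iota_p(w)|=|w|/|p|$, we have
\[ \langle\Theta(p),\Theta(p')\rangle=\langle p,p'\rangle e^{-r^2|\iota(p)-\iota(p')|^2/2},\qquad
 |D\Theta_p(w)|^2=(1+r^2)|w|^2. \]
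The operator $\int_M\Theta(F)\otimes\Theta(F)\,d\mu$ on $\mathcal{H}$ is nonnegative and of trace class.
Let $\{e_\alpha\}$ be an orthonormal basis of its eigenvectors, with eigenvalues $t_\alpha$,
and put $u_\alpha:=\langle\Theta(F),e_\alpha\rangle\in H^1$.
These functions are mutually orthogonal in $L^2(\mu)$ and satisfy $\int_Mu_\alpha^2\,d\mu=t_\alpha$.
Parseval's identity gives
\begin{gather}
\sum_\alpha u_\alpha^2=|F|^2,\qquad \sum_\alpha t_\alpha u_\alpha^2=|F|^2\sM_r(F),\label{eq:Pars}\\
\sum_\alpha\cE(u_\alpha)=(1+r^2)\cE(F)\le2r^2\lambda l.\label{eq:ene}
\end{gather}

Set $J:=\{\alpha\,|\,t_\alpha\le2\Lambda/r\}$.
On $S$ we have $\sum_{\alpha\notin J}u_\alpha^2\le|F|^2/2$ by \eqref{eq:Pars}.
Thus \eqref{eq:S} implies
\[ \sum_{\alpha\in J}\|u_\alpha\|_{L^2(\mu)}^2\ge\frac{l}{16B}. \]
Let $\Pi$ be the spectral projection of $-\cL$ onto $[0,64Br^2\lambda]$. By \eqref{eq:ene},
\[ \sum_{\alpha\in J}\|u_\alpha-\Pi u_\alpha\|_{L^2(\mu)}^2\le\frac{2r^2\lambda l}{64Br^2\lambda}=\frac{l}{32B}. \]
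The functions $u_\alpha$, $\alpha\in J$, are orthogonal and have squared norms at most $2\Lambda/r$.
Bessel's inequality therefore yields
\[ \frac{l}{32B}\le\sum_{\alpha\in J}\|\Pi u_\alpha\|_{L^2(\mu)}^2\le\frac{2\Lambda}{r}\operatorname{rank}\Pi. \]
This is the assertion with $C_2:=\max\{64\Lambda,1\}$.
\end{proof}

\subsection{The ratio estimate}

\begin{theorem}[Ratios of eigenvalues]\label{th:main}
There is an absolute constant $C$ with the following property.
Let $(M,\omega,\varphi,\Psi)$ be $(K,\ve)$-admissible, and let $j\ge0$ satisfy $\lambda_{j+1}\ge K_-$.
Then
\[ \lambda_k\le\frac{C}{\ve^3}\Big(\frac{k}{l-j}\Big)^2\lambda_l\qquad\text{for all}\ k\ge l>j. \]
In particular, if $K\ge0$, then $\lambda_k\le C\ve^{-3}(k/l)^2\lambda_l$ for all $k\ge l\ge1$.
\end{theorem}

\begin{proof}
We may assume $\lambda_l<\lambda_k$.
Then $\lambda_1,\dots,\lambda_l$ are eigenvalues, and they are positive because $M$ is connected.
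For an integer $p\ge0$, let $l_p$ be the number of indices $i\in\{j+1,\dots,l\}$ such that
$\lambda_i\in(4^{-p-1}\lambda_l,4^{-p}\lambda_l]$.
If $l_p\ge1$, then $4^{-p}\lambda_l\ge K_-$.
Given $R\ge1$, we apply Proposition~\ref{pr:count} to the corresponding $l_p$ eigenfunctions,
with $\lambda=4^{-p}\lambda_l$ and $r=2^pR$. This gives
\[ l_p\le\frac{C_2B}{2^pR}\,\cN(64BR^2\lambda_l). \]
Summing over $p$, we obtain
\[ \cN(64BR^2\lambda_l)\ge\frac{R(l-j)}{2C_2B}. \]
For $R=4C_2Bk/(l-j)$, the right hand side equals $2k\ge k+1$.
Hence $\lambda_k\le64BR^2\lambda_l$.
Since $B$ is an absolute multiple of $\ve^{-1}$, the proof is complete.
\end{proof}

Example~\ref{ex:adm}(a) now gives the answer to the question of Funano and Shioya.

\begin{corollary}\label{cr:FS}
Let $(M,\omega)$ be a compact weighted Riemannian manifold with convex or empty boundary and $\Ric_\infty\ge0$,
or an open convex subset of $\R^n$ with a smooth integrable log-concave density.
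Then the Neumann eigenvalues of $-\Delta^\omega$ satisfy
\[ \lambda_k\le C\Big(\frac kl\Big)^2\lambda_l\qquad\text{for all}\ k\ge l\ge1, \]
with an absolute constant $C$.
In particular, $\lambda_{k+1}\le\lambda_{2k}\le4C\lambda_k$ for all $k\ge1$.
\end{corollary}

\section{Ratios of multi-way isoperimetric constants}\label{sc:iso}

In this section $\varphi(s)=s$ and $\Psi\equiv0$, so that $\nu=\omega$.
We assume that $M$ is compact with convex boundary, $\nu[M]=1$ and $\Ric_\infty\ge K$.
Denote by $\Per(A)$ the perimeter of a Borel set $A$ in the interior of $M$, weighted by the density of $\nu$.
The \emph{multi-way isoperimetric constants} are
\[ h_k:=\inf_{A_0,\dots,A_k}\ \max_{0\le i\le k}\frac{\Per(A_i)}{\nu[A_i]}, \]
where $A_0,\dots,A_k$ are mutually disjoint and of positive measure.
Thus $h_1>0$ is the Cheeger constant.
For $h>0$, let $\cI(h)$ be the largest number of mutually disjoint sets $A$ of positive measure
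with $\Per(A)\le h\nu[A]$.
This number is finite, since by the relative isoperimetric inequality
the measures of such sets are bounded from below.

Let $(T_t)_{t\ge0}$ be the Neumann heat semigroup.
The reverse Poincar\'e inequality states that
\[ T_t(w^2)-(T_tw)^2\ge\frac{e^{2Kt}-1}{K}|\nabla T_tw|^2, \]
where the coefficient is $2t$ if $K=0$ (see \cite{BGL}, and \cite{Wa} for convex boundaries).
For $2K_-t\le1$ it implies
\begin{equation}\label{eq:Led}
\|\nabla T_tw\|_{L^\infty}\le\frac{\|w\|_{L^\infty}}{\sqrt t},\qquad
 \|T_t\mathbf{1}_A-\mathbf{1}_A\|_{L^1(\nu)}\le2\sqrt t\Per(A).
\end{equation}
The second inequality is due to Ledoux~\cite{Le}.
It follows from the first by applying
\[ \int_Mw(v-T_tv)\,d\nu=\int_0^t\int_M\langle\nabla T_sw,\nabla v\rangle\,d\nu\,ds \]
to smooth approximations $v$ of $\mathbf{1}_A$.

The next lemma rests on a dichotomy.
After smoothing, a set either has a superlevel set with a better isoperimetric ratio,
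or can be cut into many layers of controlled ratio.

\begin{lemma}\label{lm:slice}
Put $C_3:=2\cdot10^5$. For every $h>0$ with $h^2\ge K_-$ and every integer $r\ge1$,
\[ \cI(C_3rh)\ge r\{\cI(h)-\cI(h/2)\}. \]
\end{lemma}

\begin{proof}
Take mutually disjoint sets $A_i$, $1\le i\le\cI(h)$, with $\Per(A_i)\le h\nu[A_i]$.
Put $t:=(16h)^{-2}$ and $u_i:=T_t\mathbf{1}_{A_i}$.
Since $u_i\ge0$ and $\sum_iu_i\le1$, the sets $\{u_i>1/2\}$ are mutually disjoint.
By \eqref{eq:Led},
\[ |\nabla u_i|\le16h,\qquad \|u_i-\mathbf{1}_{A_i}\|_{L^1(\nu)}\le\frac{\nu[A_i]}{8}. \]
Set $I:=(1/2,3/4)$. The second estimate and Markov's inequality give
\begin{equation}\label{eq:band}
\nu[\{u_i\in I\}]\le\frac{\nu[A_i]}{2},\qquad
 \nu[\{u_i>s\}]\ge\frac{\nu[A_i]}{2}\quad\text{for all}\ s\in I.
\end{equation}

At most $\cI(h/2)$ indices $i$ admit some $s\in I$ with $\Per(\{u_i>s\})\le(h/2)\nu[\{u_i>s\}]$.
Fix any other index, and drop it from the notation.
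By \eqref{eq:band}, we have $\Per(\{u>s\})\ge h\nu[A]/4$ for all $s\in I$.
For $s<s'$ in $I$, the coarea formula then yields
\begin{equation}\label{eq:layer}
\nu[\{s<u\le s'\}]\ge\frac1{16h}\int_s^{s'}\Per(\{u>\tau\})\,d\tau\ge\frac{s'-s}{64}\,\nu[A].
\end{equation}
The coarea formula and \eqref{eq:band} also give $\int_I\Per(\{u>s\})\,ds\le8h\nu[A]$.
Hence the set
\[ I':=\{s\in I\,|\,\Per(\{u>s\})\le64h\nu[A]\} \]
has Lebesgue measure at least $1/8$.

Take a maximal $(20r)^{-1}$-separated subset of $I'$.
The intervals of length $(10r)^{-1}$ centered at its points cover $I'$,
so it contains $r+1$ points $s_0<\dots<s_r$.
Each layer $\{s_{p-1}<u\le s_p\}$, $1\le p\le r$, has perimeter at most $128h\nu[A]$.
By \eqref{eq:layer}, its measure is at least $\nu[A]/(1280r)$.
Its isoperimetric ratio is thus at most $C_3rh$.
We have found $r$ such layers for each of at least $\cI(h)-\cI(h/2)$ indices,
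and all of them are mutually disjoint.
\end{proof}

\begin{theorem}[Ratios of isoperimetric constants]\label{th:iso}
If $j\ge0$ satisfies $h_{j+1}^2\ge K_-$, then
\[ h_k\le10^6\,\frac{k}{l-j}\,h_l\qquad\text{for all}\ k\ge l>j. \]
In particular, if $K\ge0$, then $h_k\le10^6(k/l)h_l$ for all $k\ge l\ge1$.
\end{theorem}

\begin{proof}
Take $h>h_l$, so that $\cI(h)\ge l+1$.
Let $p_0$ be the least integer with $2^{-p_0}h<h_{j+1}$, so that $\cI(2^{-p_0}h)\le j+1$.
Given an integer $r\ge1$, apply Lemma~\ref{lm:slice} to $2^{-p}h$ and $2^pr$ for $0\le p<p_0$. We obtain
\[ l-j\le\sum_{p=0}^{p_0-1}\{\cI(2^{-p}h)-\cI(2^{-p-1}h)\}\le\frac2r\,\cI(C_3rh). \]
Choose $r$ with $4k/(l-j)\le r\le5k/(l-j)$.
Then $\cI(C_3rh)\ge2k\ge k+1$, and hence $h_k\le C_3rh$.
Letting $h\downarrow h_l$ completes the proof.
\end{proof}

For $K\ge0$, this turns any multi-way isoperimetric inequality into the concentration of $\nu$.
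Indeed, if $\nu[A]\ge1/2$, then the complement of the $r$-neighborhood of $A$
has measure at most $e^{-h_1r}/2$.
By Theorem~\ref{th:iso}, this is at most $\exp(-10^{-6}rh_k/k)/2$ for every $k\ge1$.

\section{Metric measure case and further remarks}\label{sc:rem}

For $\varphi(s)=s$, the proof of Theorem~\ref{th:main} needs no smooth structure.
We refer to \cite{AGS} for $\mathsf{RCD}(K,\infty)$ spaces and their Laplacians.

\begin{theorem}\label{th:RCD}
The conclusion of Theorem~$\ref{th:main}$, with $\ve=1$, holds for the Laplacian
of every $\mathsf{RCD}(K,\infty)$ space whose reference measure $\mu$ is a probability measure.
\end{theorem}

\begin{proof}
Apart from Lemma~\ref{lm:tail}, Section~\ref{sc:eig} uses only the spectral theorem,
the chain rule for $\Gamma$, and the fact that functions of zero energy are constant.
All of these are available here.

For $v$ in the domain of $\Delta$, it is known that $|\nabla v|\in W^{1,2}$ and
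\[ \int\big|\nabla|\nabla v|\big|^2\,d\mu\le\int(\Delta v)^2\,d\mu-K\int|\nabla v|^2\,d\mu \]
(\cite{Sa}, \cite{Gi}, \cite{DGP}).
This replaces Proposition~\ref{pr:Hess} in the proof of \eqref{eq:tail},
where we take $a=b=1$, $\beta=0$ and $\mathsf{H}^2:=\sum_j\big|\nabla|\nabla F_j|\big|^2$.
The function $\chi F_j$ is a Lipschitz $C^1$-function of $F,|\nabla F_1|,\dots,|\nabla F_l|$.
It therefore belongs to $W^{1,2}$, which justifies \eqref{eq:ibp}.
The rest of the argument for compact $M$ applies without change.
\end{proof}

\begin{remark}
(1) The powers of $k/l$ in Theorems~\ref{th:main} and \ref{th:iso} cannot be lowered.
On the flat torus $\R/\mathbb{Z}\times\R/\delta\mathbb{Z}$,
$\lambda_k$ is of order $k^2$ and $h_k$ is of order $k$ as long as $k\delta$ is small.
We have made no attempt to optimize the constants.

(2) For $K<0$, the conditions on $j$ cannot be omitted.
If one separating geodesic of a closed hyperbolic surface is pinched,
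then $\lambda_1$ and $h_1$ tend to zero while $\lambda_2$ and $h_2$ do not.

(3) Two cases are not covered.
We do not know whether Theorem~\ref{th:main} holds with a constant independent of $\ve$,
and in particular for $\theta_\varphi=1+1/N$ with $N$ finite.
At that exponent, \eqref{eq:2nd} no longer gives a direct bound on $\Delta^\omega v$.
We also have no analogue of Theorem~\ref{th:iso} for general $\varphi$,
where a substitute for \eqref{eq:Led} is missing.
\end{remark}

{\small
\begin{thebibliography}{KLLOT}

\bibitem[AGS]{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e,
Metric measure spaces with Riemannian Ricci curvature bounded from below,
Duke Math.\ J.\ {\bf 163} (2014), 1405--1490.

\bibitem[BGL]{BGL} D.~Bakry, I.~Gentil and M.~Ledoux,
Analysis and geometry of Markov diffusion operators, Springer, 2014.

\bibitem[DGP]{DGP} C.~Debin, N.~Gigli and E.~Pasqualetto,
Quasi-continuous vector fields on RCD spaces, Potential Anal.\ {\bf 54} (2021), 183--211.

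\bibitem[DM]{DM} J.~Denzler and R.~J.~McCann,
Fast diffusion to self-similarity: complete spectrum, long-time asymptotics, and numerology,
Arch.\ Ration.\ Mech.\ Anal.\ {\bf 175} (2005), 301--342.

\bibitem[Fu]{Fu} K.~Funano,
Eigenvalues of Laplacian and multi-way isoperimetric constants on weighted Riemannian manifolds,
arXiv:1307.3919.

\bibitem[FS]{FS} K.~Funano and T.~Shioya,
Concentration, Ricci curvature, and eigenvalues of Laplacian,
Geom.\ Funct.\ Anal.\ {\bf 23} (2013), 888--936.

\bibitem[Gi]{Gi} N.~Gigli,
Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below,
Mem.\ Amer.\ Math.\ Soc.\ {\bf 251} (2018).

\bibitem[KM]{KM} A.~V.~Kolesnikov and E.~Milman,
Brascamp--Lieb-type inequalities on weighted Riemannian manifolds with boundary,
J.\ Geom.\ Anal.\ {\bf 27} (2017), 1680--1702.

\bibitem[KLLOT]{KLLOT} T.~C.~Kwok, L.~C.~Lau, Y.~T.~Lee, S.~Oveis Gharan and L.~Trevisan,
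Improved Cheeger's inequality: analysis of spectral partitioning algorithms through higher order spectral gap,
Proceedings of STOC 2013, 11--20.

\bibitem[Le]{Le} M.~Ledoux,
Spectral gap, logarithmic Sobolev constant, and geometric bounds,
Surveys in differential geometry IX, 219--240, International Press, 2004.

\bibitem[LOT]{LOT} J.~R.~Lee, S.~Oveis Gharan and L.~Trevisan,
Multiway spectral partitioning and higher-order Cheeger inequalities,
J.\ ACM {\bf 61} (2014), Article 37.

\bibitem[Liu]{Liu} S.~Liu,
An optimal dimension-free upper bound for eigenvalue ratios, arXiv:1405.2213.

\bibitem[Mc]{Mc} R.~J.~McCann,
A convexity principle for interacting gases, Adv.\ Math.\ {\bf 128} (1997), 153--179.

\bibitem[MBO]{MBO} B.~Merriman, J.~K.~Bence and S.~J.~Osher,
Motion of multiple junctions: a level set approach,
J.\ Comput.\ Phys.\ {\bf 112} (1994), 334--363.

\bibitem[Mi]{Mi} E.~Milman,
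On the role of convexity in isoperimetry, spectral gap and concentration,
Invent.\ Math.\ {\bf 177} (2009), 1--43.

\bibitem[OT1]{OT1} S.~Ohta and A.~Takatsu,
Displacement convexity of generalized relative entropies, Adv.\ Math.\ {\bf 228} (2011), 1742--1787.

\bibitem[OT2]{OT2} S.~Ohta and A.~Takatsu,
Displacement convexity of generalized relative entropies.~II,
Comm.\ Anal.\ Geom.\ {\bf 21} (2013), 687--785; arXiv:1112.5554.

\bibitem[Ot]{Ot} F.~Otto,
The geometry of dissipative evolution equations: the porous medium equation,
Comm.\ Partial Differential Equations {\bf 26} (2001), 101--174.

\bibitem[Sa]{Sa} G.~Savar\'e,
Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow
in $\mathrm{RCD}(K,\infty)$ metric measure spaces,
Discrete Contin.\ Dyn.\ Syst.\ {\bf 34} (2014), 1641--1661.

\bibitem[Sch]{Sch} I.~J.~Schoenberg,
Metric spaces and positive definite functions,
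Trans.\ Amer.\ Math.\ Soc.\ {\bf 44} (1938), 522--536.

\bibitem[Se]{Se} C.~Seis,
Long-time asymptotics for the porous medium equation: the spectrum of the linearized operator,
J.\ Differential Equations {\bf 256} (2014), 1191--1223.

\bibitem[Vi]{Vi} C.~Villani, Optimal transport, old and new, Springer, 2009.

\bibitem[Wa]{Wa} F.-Y.~Wang,
Analysis for diffusion processes on Riemannian manifolds, World Scientific, 2014.

\end{thebibliography}
}
\end{document}
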